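# Dynamics of Ginzburg–Landau vortices on surfaces beyond logarithmic accuracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ginzburg–Landau heat flow for tangent vector fields on a closed surface. As the core size $\varepsilon$ tends to zero, the vortices are known to follow the gradient flow of the renormalized energy, but the corrections to this law are of order $1/|\log\varepsilon|$. We derive an explicit motion law with memory, whose kernel is built from the heat kernel, and we prove that it describes the flow up to an error $\varepsilon^\alpha$. The estimate holds for ill-prepared data and persists through the annihilation of dipoles. For almost every initial configuration it is valid on every bounded interval of rescaled time. We also compute the first correction to the classical law.

## 1. Introduction and Main Result

A moving vortex disturbs the phase of the order parameter, and the phase needs time to relax. The friction felt by a vortex should therefore depend on its past. In this paper we make this dependence rigorous.

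Let $M$ be a closed oriented Riemannian surface with Gauss curvature $\kappa$ and Levi-Civita connection $D$. Let $i$ be the rotation by $\pi/2$. For a tangent vector field $u$ we set
$$F_\varepsilon(u)=\int_M e_\varepsilon(u),\qquad e_\varepsilon(u)=\frac12|Du|^2+\frac1{4\varepsilon^2}(1-|u|^2)^2,$$
and we consider the flow
$$\partial_tu=\Delta u+\varepsilon^{-2}(1-|u|^2)u,\qquad u(0)=u^0_\varepsilon .\tag{1.1}$$
Time is not rescaled, so the vortices move over times of order $L:=|\log\varepsilon|$.

We identify $1$-forms with vector fields. The current and the vorticity of $u$ are
$$j(u)=(Du,iu),\qquad \omega(u)=\operatorname{curl}j(u)+\kappa .$$
The curl-free part of $j(u)$ is $\xi(u)+\nabla\varphi(u)$. Here the *flux* $\xi(u)=\mathbb Pj(u)$ is the harmonic part, and $\varphi(u)$ has mean zero.

Fix charges $d_k=\pm1$ with $\sum_{k=1}^nd_k=\chi(M)$. For $\mathbf a=(a_1,\dots,a_n)$ write $\omega_{\mathbf a}=2\pi\sum d_k\delta_{a_k}$. Ignat and Jerrard [IJ], extending [BBH], computed the renormalized energy $W(\mathbf a,\xi)$ of the vortices. They also showed that the admissible fluxes form an affine lattice $\mathcal L(\mathbf a)$. Canevari and Segatti [CS] proved that, for well-prepared data and until the first collision, the vortices of $u(Lt)$ converge to the solution of
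$$\pi a_k'=-\nabla_{a_k}W(\mathbf a,\xi),\qquad \xi'=-2\pi\,\mathbb P\sum_ld_l\,ia_l'\,\delta_{a_l}.\tag{1.2}$$
The second equation expresses the constraint $\xi\in\mathcal L(\mathbf a)$.

In the plane, this law is due to Lin [Li], Jerrard and Soner [JS], and Sandier and Serfaty [SS]. It was continued past collisions by Bethuel, Orlandi and Smets [BOS] and by Serfaty [Se]. Complex-valued maps on surfaces were treated by Chen and Sternberg [ChS].

All these theorems give the leading order in $1/L$, and the quantitative estimates of Kurzke and Spirn [KS] are logarithmic as well. This is a real limitation, since $1/L$ is not small even when $\varepsilon=10^{-4}$. For the Gross–Pitaevskii equation there is no friction, and Jerrard and Spirn [JSp] obtained errors that are powers of $\varepsilon$.

For the heat flow, formal asymptotics going back to Neu [Ne], Bodenschatz, Pesch and Kramer [BPK], and Pismen, Rodriguez and Sirovich [PR, RPS] predict a finer law. In it the vortices are coupled to a heat equation for the phase, and the mobility depends on the velocity and on the history. To our knowledge this prediction has not been justified for the initial value problem, even in the flat case. A nonlocal law of a similar kind governs the special solutions of the harmonic map flow constructed in [DPW].

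**The law with memory.** Let $p_t$ be the heat kernel of $M$. Set
$$G_t=\int_t^\infty\big(p_s-|M|^{-1}\big)\,ds,\qquad \mathsf k_t(x,y)v=4\pi^2\,i\nabla_x\big(i\nabla_yG_t(x,y),v\big)\quad(v\in T_yM),$$
$$\lambda_\tau=\pi\log\frac{2\sqrt\tau}{\varepsilon}+\gamma-\frac\pi2(1+\gamma_E).$$
Here $\gamma$ is the core energy, see (2.4), and $\gamma_E$ is Euler's constant. The law is
$$\begin{aligned}
\lambda_\tau\dot{\bar a}_k(t)+\sum_ld_kd_l\int_0^t\mathsf k_{t-s+\tau}\big(\bar a_k(t),\bar a_l(s)\big)\,\dot{\bar a}_l(s)\,ds&=-\nabla_{a_k}W(\bar{\mathbf a},\bar\xi)-2\pi d_k\,i\nabla e^{(t+\tau)\Delta}\varphi^0(\bar a_k),\\
\dot{\bar\xi}&=-2\pi\,\mathbb P\sum_ld_l\,i\dot{\bar a}_l\,\delta_{\bar a_l}.
\end{aligned}\tag{1.3}$$
Two opposite vortices are deleted when their distance reaches $\sqrt\tau$. Their past motion remains in the memory term.

The *resolution* $\tau$ only decides how the friction is split between its instantaneous and its delayed part. **We take $\tau=\varepsilon$.** Any fixed power $\varepsilon^b$ with $0<b<2$ works in the same way. The system has a unique global solution. It carries a phase $\bar\varphi$ and an energy $\mathcal E$, both defined in Section 3.1.

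We call a collision in (1.2) *simple* if all the $a_k$ have limits, and exactly two of these limits coincide, those of an opposite pair. The solution is then continued by deleting the pair and keeping the limit of $\xi$.

We consider $H^1$ initial data such that, for some $\delta>0$, distinct points $a^0_k$ and $\xi^0\in\mathcal L(\mathbf a^0)$,
$$|u^0_\varepsilon|\le1,\qquad \|\omega(u^0_\varepsilon)-\omega_{\mathbf a^0}\|_\flat\to0,\qquad \xi(u^0_\varepsilon)\to\xi^0,\qquad F_\varepsilon(u^0_\varepsilon)\le\pi(n+2-\delta)L.\tag{1.4}$$
Here $\|\cdot\|_\flat$ is the norm dual to $\max\{\|\phi\|_\infty,\|\nabla\phi\|_\infty\}$. The excess energy may thus be almost $2\pi L$, which is the cost of one more pair.

We start (1.3) with $\varphi^0=\varphi(u^0_\varepsilon)$ and $\bar\xi(0)=\xi(u^0_\varepsilon)$. We take for $\bar{\mathbf a}(0)$ a minimizer of $\|\omega(u^0_\varepsilon)-\omega_{\mathbf b}\|_\flat$ among the $\mathbf b$ in a fixed small closed neighbourhood of $\mathbf a^0$.

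**Theorem 1.** *Assume (1.4). Suppose that the solution $(\mathbf a,\xi)$ of (1.2) issued from $(\mathbf a^0,\xi^0)$ has only simple collisions in $[0,T]$, and none at time $T$. Then there is $\alpha>0$ such that the following holds for all small $\varepsilon$.*

1. *For every $t\in[0,TL]$,*
$$\operatorname{Err}(t):=\|\omega(u(t))-\omega_{\bar{\mathbf a}(t)}\|_\flat+\|\xi(u(t))-\bar\xi(t)\|_{L^2}+\|\varphi(u(t))-\bar\varphi(t)\|_{L^2}\le\varepsilon^\alpha .$$
2. *Outside a set of times of measure at most $\varepsilon^\alpha$, the set $\{|u(t)|\le1/2\}$ is covered by one disc of radius $C\varepsilon$ and index $d_k$ for each surviving $\bar a_k(t)$. The centre of this disc lies within $\varepsilon^\alpha$ of $\bar a_k(t)$. If $n(t)$ is the number of survivors, then*
$$\big|F_\varepsilon(u(t))-n(t)(\pi L+\gamma)-\mathcal E(t)\big|\le\varepsilon^\alpha .$$
3. *$(\bar{\mathbf a},\bar\xi)(Lt)\to(\mathbf a,\xi)(t)$ locally uniformly away from the collision times.*

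The hypothesis on the collisions is generic.

**Theorem 2.** *For almost every $\mathbf a^0\in M^n$ and every $\xi^0\in\mathcal L(\mathbf a^0)$, all the collisions of (1.2) in $[0,\infty)$ are simple.*

In particular, for almost every configuration the convergence theorem of [CS] holds for all times and for ill-prepared data. We also obtain its first correction. Define the mobility matrix
$$\mathsf m_{kl}(\mathbf a)=\lim_{\tau\to0}\Big(d_kd_l\int_\tau^\infty\mathsf k_t(a_k,a_l)\,dt+\delta_{kl}(\lambda_\tau-\pi L)\,\mathrm{Id}\Big),$$
which does not depend on $\varepsilon$.

**Corollary 3.** *Assume in addition that $T$ precedes the first collision and that $\|\nabla\varphi^0\|_{L^2}\le C$. Let $\mathbf b$ solve $(\pi L+\mathsf m(\mathbf b))\dot{\mathbf b}=-\nabla W$, with the same flux equation and initial values as $\bar{\mathbf a}$. Then, on $[0,TL]$,*
$$\|\omega(u(t))-\omega_{\mathbf b(t)}\|_\flat\le C\big(L^{-3/2}+L^{-1}\|\nabla\varphi^0\|_{L^2}\big).$$

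It follows that the error of (1.2) can be exactly of order $1/L$ (Remark 3.5), whereas (1.3) is correct to all orders in $1/L$. On a flat torus, (1.1) is the usual periodic Ginzburg–Landau equation, and Theorem 1 appears to be new there too. We do not optimize $\alpha$, which depends on $\delta$ and on the limit trajectory. Collisions that are not simple are not covered.

As a formal check on the constants, take one vortex moving at constant speed $v$ in the plane. The friction in (1.3) is then $\pi\log(v_0/(\varepsilon v))$ with $v_0=4e^{\gamma/\pi-\gamma_E}$. With $\gamma\approx1.197$ this gives $v_0\approx3.29$, the value found in [BPK, PR].

The proof does not construct an approximate solution. We show instead that the true vortices almost solve (1.3), and that (1.3) is stable. At most times $\partial_tu$ is moderately small, and we then treat (1.1) as an elliptic equation, as in [Se]. Mironescu's Pohozaev identity [Mi] determines the cores up to a power of $\varepsilon$ (Section 4). We then use the local energy identity, as in [JS], with a Gaussian weight. This weight turns the stress integral into the heat extension of the phase (Section 5). Each collision dissipates a fixed multiple of $L$, which prevents the pair from reappearing.

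## 2. Preliminary Material

### 2.1. Notation and coordinates

The parameter $\varepsilon$ is always small, and the constants $C,c$ do not depend on it. We write $A\lessapprox B$ if $A\le CL^CB$. We write $\|\cdot\|_q$ for $L^q$ norms, in space or in time as the context indicates.

We embed $M$ isometrically in a Euclidean space. The nearest point projection is $P$, and $P_y$ is the orthogonal projection onto $T_yM$. Thus $\mathsf k_t(x,y)$, composed with $P_y$, is a matrix. For a vector-valued function $R$ on a time interval $[0,t_1]$ we set
$$\|R\|_*=\sup_{t\le t_1}\Big|\int_0^tR\Big|.$$

Around a point $z$ we use isothermal coordinates $x=re^{i\vartheta}$, centred at $z$, in which the metric is $\Omega|dx|^2$ with $\Omega=1+O(r^2)$. We denote the coordinate discs by $B_r(z)$. In a smooth unit frame, $u$ is represented by a complex function $v$.

### 2.2. The heat kernel and the standard vortex

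We use the short-time expansion of the heat kernels on functions and on $1$-forms [BGV, Theorem 2.30]. Together with the spectral gap, it gives for $q\ge1$
$$|\partial_t^{q'}\nabla^qG_t(x,y)|\le Ce^{-ct}\big(t+\operatorname{dist}(x,y)^2\big)^{-q'-q/2}.\tag{2.1}$$
The function $\operatorname{dist}^2$ vanishes to second order on the diagonal. Hence $|\nabla^3p_t(x,x)|\le Ct^{-2}$ for $t\le1$, and the expansion also gives
$$\begin{gathered}\mathsf k_t(x,x)=\frac{\pi}{2t}P_x+O(1+|\log t|)\quad\text{in }C^1(M)\text{ for }t\le1,\\ |\nabla\mathsf k_t(x,y)|\le Ce^{-ct}\big(t^{-1}+t^{-2}\operatorname{dist}(x,y)\big).\end{gathered}\tag{2.2}$$
Moreover, for $q=1,2$,
$$\begin{gathered}\|\nabla^qe^{t\Delta}\phi\|_\infty\le Ce^{-ct}t^{-q/2}\|\nabla\phi\|_2,\\ \|\nabla e^{t\Delta}\phi\|_\infty\le C\min\Big\{e^{-ct}t^{-1}\|\phi\|_2,\ \sqrt{\log(2+1/t)}\,\|\Delta\phi\|_2\Big\}.\end{gathered}\tag{2.3}$$

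Let $U=f(r)e^{i\vartheta}$ be the planar vortex of degree one with $\varepsilon=1$. Its profile satisfies $f'>0$, the quotient $f(r)/r$ is smooth and positive at $0$, and $1-f^2+rf'=O(r^{-2})$ at infinity [HH]. The core energy is defined by
$$\int_{B_R}e_1(U)=\pi\log R+\gamma+O(R^{-2}).\tag{2.4}$$

### 2.3. Conservation laws

Set $V=1-|u|^2$, $h=\Delta u+\varepsilon^{-2}Vu$ and $N=\|h\|_2$. The stress tensor is $\mathsf T=Du\otimes Du-e_\varepsilon(u)\,\mathrm{Id}$. Commuting covariant derivatives, we get
$$|\operatorname{div}\mathsf T-(h,Du)|\le C|Du|.\tag{2.5}$$

Let $u$ solve (1.1) with data (1.4), so that $h=\partial_tu$. Then $|u|\le1$, the energy decreases, and $\int_0^\infty N^2\,dt\le CL$. For $t\ge\varepsilon^2$, parabolic estimates give $\varepsilon|Du|+\varepsilon^2|D^2u|\le C$.

With $\sigma=(\partial_tu,iu)$ and $Q=2i\,(Du,i\partial_tu)$, we have
$$\begin{gathered}\partial_te_\varepsilon=\operatorname{div}(\partial_tu,Du)-|\partial_tu|^2,\qquad\operatorname{div}j=\sigma,\\ \partial_tj=\nabla\sigma-iQ,\qquad\partial_t\omega+\operatorname{div}Q=0.\end{gathered}\tag{2.6}$$
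Therefore $\xi=\xi(u)$ and $\varphi=\varphi(u)$ solve the linear equations
$$\partial_t\xi=-\mathbb P(iQ),\qquad \partial_t\varphi=\Delta\varphi+\int_M\big(i\nabla_yG_0(\cdot,y),Q(y)\big)\,dy.\tag{2.7}$$

Fix a smooth function $\Theta$ on $[0,1]$ with $\Theta(s)=1/s$ for $s\ge1/4$. Define
$$\hat\jmath=\Theta(|u|^2)j,\quad\hat\sigma=\Theta(|u|^2)\sigma,\quad\hat\omega=\operatorname{curl}\hat\jmath+\kappa,\quad\hat Q=i(\partial_t\hat\jmath-\nabla\hat\sigma).$$
Then $\partial_t\hat\omega+\operatorname{div}\hat Q=0$. Both $\hat\omega$ and $\hat Q$ are supported in $\{|u|\le1/2\}$. If $|u|>1/2$ on the boundary of a disc, the integral of $\hat\omega$ over the disc is $2\pi$ times the index. Finally, $F_\varepsilon(u)\le CL$ implies
$$\|\omega\|_1+\|\hat\omega\|_1\lessapprox1,\quad\|Q\|_1+\|\hat Q\|_1\lessapprox N,\quad\|j-\hat\jmath\|_1\lessapprox\varepsilon,\quad\|\sigma-\hat\sigma\|_1\lessapprox\varepsilon N.\tag{2.8}$$

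## 3. The renormalized energy and the law with memory

Let $\rho(\mathbf a)$ be the minimum of $1$ and of the mutual distances of the $a_k$. Let $\psi_0=-\int G_0(\cdot,y)\kappa(y)\,dy$ and
$$j_{\mathbf a}=-i\nabla\Big(2\pi\sum_kd_kG_0(\cdot,a_k)+\psi_0\Big).$$
By [IJ, Proposition 2.4], $W(\mathbf a,\xi)=W_0(\mathbf a)+\frac12\|\xi\|_2^2$. Here $W_0$ is the sum of $4\pi^2\sum_{k<l}d_kd_lG_0(a_k,a_l)$ and of a smooth function on $M^n$. We use this formula for every harmonic $\xi$.

In isothermal coordinates, $G_0(x,y)+\frac1{2\pi}\log|x-y|$ is smooth. Near $a_k$ we therefore have $j_{\mathbf a}=d_k\nabla\vartheta+j^k_{\mathbf a}$, with $|\nabla^qj^k_{\mathbf a}|\le C\rho(\mathbf a)^{-1-q}$ for $q=0,1$. By [CS, Lemmas 3.5 and 3.11],
$$\nabla_{a_k}W(\mathbf a,\xi)=2\pi d_k\,i\big(j^k_{\mathbf a}+\xi\big)(a_k).\tag{3.1}$$

Given a curve $\mathbf a$ and an initial flux, let $\xi[\mathbf a]$ solve the flux equation in (1.3). For harmonic $\zeta$, the increment of $(\xi[\mathbf a],\zeta)_{L^2}$ is $2\pi\sum d_l\int(i\zeta(a_l),\dot a_l)\,dt$. This is a sum of line integrals of a curl-free field. Hence $\xi[\mathbf a]$ depends only on the endpoints and on the homotopy classes of the paths, and it is Lipschitz in the endpoints.

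### 3.1. The energy identity

Define $\bar\varphi$ by
$$\partial_t\bar\varphi=\Delta\bar\varphi+2\pi\sum_ld_l\big(i\nabla_yG_{\tau/2}(\cdot,\bar a_l),\dot{\bar a}_l\big),\qquad\bar\varphi(0)=e^{\tau\Delta/2}\varphi^0.\tag{3.2}$$
By Duhamel's formula, the first equation in (1.3) reads
$$\lambda_\tau\dot{\bar a}_k=-\nabla_{a_k}W-2\pi d_k\,i\nabla e^{\tau\Delta/2}\bar\varphi(\bar a_k).\tag{3.3}$$
We set
$$\mathcal E=W(\bar{\mathbf a},\bar\xi)+\tfrac12\|\nabla\bar\varphi\|_2^2,\qquad\mathcal D=\lambda_\tau|\dot{\bar{\mathbf a}}|^2+\|\Delta\bar\varphi\|_2^2,\qquad\bar\rho=\rho(\bar{\mathbf a}).$$

**Lemma 3.1.** *Suppose that $\bar\rho(0)\ge c$ and $\|\bar\xi(0)\|_2^2+\|\nabla\varphi^0\|_2^2\le CL$. Then (1.3) has a unique global solution. Between deletions, $\dot{\mathcal E}=-\mathcal D$. Moreover,*
$$\|\bar\xi\|_2^2+\|\nabla\bar\varphi\|_2^2+\int_0^\infty\mathcal D\le CL,\qquad\text{so that}\quad\int_0^\infty|\dot{\bar{\mathbf a}}|^2\le C.$$

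*Proof.* The system is semilinear parabolic, with a locally Lipschitz nonlinearity. The identity follows by testing (3.2) with $-\Delta\bar\varphi$ and (3.3) with $\dot{\bar a}_k$.

Opposite vortices stay at distance at least $\sqrt\tau$, so every term of $W_0$ is at least $-CL$. Hence a deletion raises $\mathcal E$ by at most $CL$, and $\mathcal E\le CL$ at all times. This gives the bounds. It also prevents vortices of equal sign from meeting. (If several pairs reach the distance $\sqrt\tau$ together, we delete them in a fixed order.) $\square$

### 3.2. Change of resolution and stability

For an $H^1$ curve $\mathbf a$ on $[0,t_1]$, let $\mathcal M^\tau_k[\mathbf a]$ be the memory term in (1.3). Given an initial flux and an initial phase $\phi$, the residual of $\mathbf a$ at resolution $\tau$ is
$$\mathcal R^\tau_k[\mathbf a]=\lambda_\tau\dot a_k+\mathcal M_k^\tau[\mathbf a]+\nabla_{a_k}W(\mathbf a,\xi[\mathbf a])+2\pi d_k\,i\nabla e^{(t+\tau)\Delta}\phi(a_k).$$
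In this subsection $\tau$ is arbitrary, and $\mathcal M^\infty=0$.

**Lemma 3.2.** *For $0<\tau<\tau'\le\infty$,*
$$\Big\|\mathcal M^\tau_k[\mathbf a]-\mathcal M^{\tau'}_k[\mathbf a]-\sum_ld_kd_l\Big(\int_\tau^{\tau'}\mathsf k_h(a_k,a_l)\,dh\Big)\dot a_l\Big\|_*\le C\min\{1,\sqrt{\tau'}\}\big(\|\dot{\mathbf a}\|_2+\|\dot{\mathbf a}\|_2^2\big).$$

*Proof.* Let $K_h=\mathsf k_{h+\tau}-\mathsf k_{h+\tau'}$. By (2.1), $|\nabla^qK_h|\le Ce^{-ch}h^{-1-q/2}\min\{1,\tau'/h\}$. The $l$-th term of $\int_0^t(\mathcal M^\tau_k-\mathcal M^{\tau'}_k)$ is $d_kd_l$ times
$$\int_0^t\int_0^{t-s}K_h\big(a_k(s+h),a_l(s)\big)\,dh\ \dot a_l(s)\,ds.$$
Replacing $a_k(s+h)$ by $a_k(s)$ costs at most $\|\dot{\mathbf a}\|_2^2\int_0^\infty h\|\nabla K_h\|_\infty\,dh$. Extending the inner integral to $(0,\infty)$ costs at most $\|\dot{\mathbf a}\|_2\int_0^\infty\sqrt h\,\|K_h\|_\infty\,dh$. Both integrals are at most $C\min\{1,\sqrt{\tau'}\}$. Finally, $\int_0^\infty K_h\,dh=\int_\tau^{\tau'}\mathsf k_h\,dh$. $\square$

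We have $\lambda_{\tau'}-\lambda_\tau=\frac\pi2\log(\tau'/\tau)$. Suppose that $t_1+\|\dot{\mathbf a}\|_2\lessapprox1$, $\rho(\mathbf a)\ge\rho_*$ and $\sqrt\tau\le\ell\le\rho_*^2$. Then the lemma, together with (2.1) and (2.2), gives
$$\big\|(\lambda_\tau\dot{\mathbf a}+\mathcal M^\tau[\mathbf a])-(\lambda_{\ell^2}\dot{\mathbf a}+\mathcal M^{\ell^2}[\mathbf a])\big\|_*\lessapprox\ell.\tag{3.4}$$

**Lemma 3.3.** *There are $\mu_0,c_0>0$, depending only on $M$ and $n$, with the following property. Let $\tau=\varepsilon^{2\mu}$ with $0<\mu\le\mu_0$, and let $t_1\le CL$. Let the initial flux and $\nabla\phi$ have $L^2$ norms at most $C\sqrt L$. Let $\mathbf a,\mathbf b$ be curves with $\|\dot{\mathbf a}\|_2+\|\dot{\mathbf b}\|_2\le C$ and $|\mathbf a-\mathbf b|\le c_0\rho(\mathbf b)$. Then*
$$\sup|\mathbf a-\mathbf b|\le C\Big(|\mathbf a(0)-\mathbf b(0)|+\|\mathcal R^\tau[\mathbf a]\|_*+\|\mathcal R^\tau[\mathbf b]\|_*\Big)\exp\Big(C\sqrt L+\frac CL\int_0^{t_1}\rho(\mathbf b)^{-2}\Big).$$

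*Proof.* Set $B(t)=\sup_{[0,t]}|\mathbf a-\mathbf b|$, $w=|\dot{\mathbf a}|+|\dot{\mathbf b}|$ and $\rho=\rho(\mathbf b)$. Note that $\|w\|_1\le C\sqrt L$, so both fluxes are $O(\sqrt L)$. By (3.1) and (2.3), the last two terms of the two residuals differ by at most $m_1B$, where
$$m_1=C\rho^{-2}+C\sqrt L\Big(1+\frac{e^{-ct}}{t+\tau}\Big).$$

For the memory we interpolate. Let $a^\theta_k=P((1-\theta)b_k+\theta a_k)$, $x=a^\theta_k$ and $y=a_l^\theta$. We differentiate in $\theta$ the integral
$$\iint_{0<s<t'<t}\mathsf k_{t'-s+\tau}\big(x(t'),y(s)\big)\,\dot y(s)\,ds\,dt'.$$
For the term containing $\partial_\theta\dot y$ we use
$$\mathsf k\,\partial_\theta\dot y=(\partial_s+\partial_{t'})\big[\mathsf k\,\partial_\theta y(s)\big]-\nabla\mathsf k\cdot\big(\dot x(t'),\dot y(s)\big)\,\partial_\theta y(s).$$
The field $\partial_s+\partial_{t'}$ is tangent to the diagonal. The boundary terms therefore lie on $\{s=0\}$ and $\{t'=t\}$, and by (2.1) they are at most $C_1\log(1/\tau)B(t)$, with $C_1=C_1(M)$. All the other terms are bounded by $\int_0^tm_2B$, where
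$$m_2(t')=C\int_0^{t'}\big|\nabla\mathsf k_{t'-s+\tau}(x(t'),y(s))\big|\,\big(w(s)+w(t')\big)\,ds.$$

If $k=l$, we use (2.2) and $\operatorname{dist}(x(t'),x(s))\le C\int_s^{t'}w$. This gives $\int m_2\le CL(\|w\|_1+\|w\|_2^2)\le CL^{3/2}$.

If $k\ne l$, we use that the curves are $\frac12$-Hölder. Thus
$$t'-s+\operatorname{dist}(x(t'),y(s))^2\ge c\max\{\rho(s),\rho(t')\}^2,$$
and (2.1) gives $\int m_2\le C\int w/\rho\le C+C\int\rho^{-2}$.

We now subtract the two residuals, integrate in time, and average over $\theta$. We obtain
$$\lambda_\tau B(t)\le\lambda_\tau B(0)+\|\mathcal R^\tau[\mathbf a]\|_*+\|\mathcal R^\tau[\mathbf b]\|_*+C(M,n)\mu L\,B(t)+\int_0^tmB,$$
with $\int m\le CL^{3/2}+C\int\rho^{-2}$. For small $\mu_0$ we have $\lambda_\tau\ge L$, and the fourth term can be absorbed. Gronwall's lemma concludes the proof. $\square$

### 3.3. Collisions

From now on $\tau=\varepsilon$. Let $T_1<\dots<T_p$ be the collision times in Theorem 1, and set $\bar t_0=T_0=0$.

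**Proposition 3.4.** *Suppose that $(\bar{\mathbf a},\bar\xi)(0)\to(\mathbf a^0,\xi^0)$ and $\|\nabla\varphi^0\|_2^2\le CL$. Then there are exactly $p$ deletions in $[0,TL]$. They occur at times $\bar t_q$ with $\bar t_q/L\to T_q$, and statement (3) of Theorem 1 holds. On $[\bar t_p,TL]$ we have $\bar\rho\ge c$.*

*Moreover, fix $q$ and let $t(r)$ be the first time after $\bar t_{q-1}$ at which $\bar\rho=r$. For $\sqrt\varepsilon\le r\le c$,*
$$\int_{\bar t_{q-1}}^{t(r)}\bar\rho^{-2}\le CL\log\frac1r,\qquad\mathcal E(t(r))\le C-c\log\frac1r,\qquad\bar t_q-t(r)\le CLr^c.\tag{3.5}$$

*Proof.* We argue by induction on $q$. Assume that $\bar t_{q-1}/L$ converges to $T_{q-1}$, and that the positions and the flux at time $\bar t_{q-1}$ converge to those of (1.2).

*Step 1 (Before the collision).* We restart (3.2)–(3.3) at time $\bar t_{q-1}$ and apply Lemma 3.2 with $\tau'=\infty$. As long as $\bar\rho\ge c$, (2.2) and (2.3) give
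$$\big\|(\pi L+\mathsf m(\bar{\mathbf a}))\dot{\bar{\mathbf a}}+\nabla W\big\|_*\le C\big(\|\dot{\bar{\mathbf a}}\|_2+\|\dot{\bar{\mathbf a}}\|_2^2+\|\nabla\bar\varphi(\bar t_{q-1})\|_2\big).\tag{3.6}$$
By Lemma 3.1 it follows that $\|\pi L\dot{\bar{\mathbf a}}+\nabla W\|_*\le C\sqrt L$. Gronwall's lemma shows that $(\bar{\mathbf a},\bar\xi)(Lt)$ converges to $(\mathbf a,\xi)(t)$ uniformly before any fixed $S<T_q$. The same argument handles the interval after the last deletion.

*Step 2 (Energy near the collision).* Fix a small product $\mathcal U$ of discs centred at the points $a_k(T_q-)$. While $\bar{\mathbf a}$ stays in $\mathcal U$, the flux is bounded and
$$|W-2\pi\log\bar\rho|\le C,\qquad|\nabla W|\ge1/\bar\rho .$$
Fix $S<S'<T_q$ such that $\mathbf a([S,T_q))$ lies well inside $\mathcal U$. By Lemma 3.1 there is $t_*\in[SL,S'L]$ with $\|\Delta\bar\varphi(t_*)\|_2\le C$. Hence $\mathcal E(t_*)\le C$. Also $\bar\rho\ge c$ on $[\bar t_{q-1},t_*]$.

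The following estimates hold after $t_*$, until $\bar{\mathbf a}$ leaves $\mathcal U$ or a deletion occurs. By (3.3) and (2.3),
$$\bar\rho^{-1}\le C\sqrt{L\mathcal D},\qquad|\dot{\bar{\mathbf a}}|\le C\sqrt{\mathcal D/L},\qquad\text{hence}\quad\Big|\frac d{dt}\log\bar\rho\Big|\le C\mathcal D.$$
Thus $\mathcal E(t)\le C-c\log(1/r)$ for $t\ge t(r)$. On the other hand, $\mathcal E\ge2\pi\log\bar\rho-C$. Therefore
$$\bar\rho(t)\le Cr^{c}\quad\text{for }t\ge t(r),\qquad\quad\frac1{CL}\int_{t_*}^t\bar\rho^{-2}\le\int_{t_*}^t\mathcal D\le C+2\pi\log\frac1{\bar\rho(t)}.$$
This proves the first two estimates in (3.5).

*Step 3 (Collapse).* Let $t\ge t(r)$, and suppose that $\bar\rho$ has not reached $r/2$ before time $t$. The last display gives $t-t(r)\le CLr^{2c}\log(1/r)$. By the Cauchy–Schwarz inequality, the length of the trajectory on $[t(r),t]$ is at most $Cr^c\log(1/r)$.

We sum these bounds over dyadic radii, starting from a fixed small $r_1$. By Step 1, at time $t(r_1)$ the trajectory is well inside $\mathcal U$. It then travels a distance at most $Cr_1^{c/2}$, so it cannot leave $\mathcal U$. Hence the pair is deleted, and the third estimate in (3.5) holds. Letting $\varepsilon\to0$ and then $r_1\to0$, we recover the induction hypothesis at $\bar t_q$. $\square$

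*Proof of Corollary 3, assuming Theorem 1.* Now $\mathcal E$ stays bounded. Hence $\|\dot{\bar{\mathbf a}}\|_2^2\le C/L$, and $\bar{\mathbf a}$ has bounded length. The right-hand side of (3.6) is at most $C(L^{-1/2}+\|\nabla\varphi^0\|_2)$.

The quantity $\int\mathsf m(\mathbf a)\dot{\mathbf a}\,dt$ is the line integral of a $C^1$ form. For two nearby curves of bounded length, its values differ by at most $C$ times their uniform distance. We subtract the equation for $\mathbf b$, absorb this term, and apply Gronwall's lemma. $\square$

**Remark 3.5.** Suppose that $\|\nabla\varphi^0\|_2\to0$ and that $\mathsf m(\mathbf a^0)\mathbf a'(0)\ne0$. Then Corollary 3 shows that the true vortices differ by exactly the order $1/L$ from the solution of (1.2) with the same initial values. The second condition holds when $\mathbf a^0$ contains one sufficiently short dipole $a_1,a_2$. Indeed, $\mathsf m_{12}=\pi\log\operatorname{dist}(a_1,a_2)\,P_{a_2}+O(1)$ by (2.1) and (2.2), while the other entries stay bounded.

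*Proof of Theorem 2.* We use a volume argument of the kind applied to Hamiltonian vortices in [DP]. The set $\mathcal X=\{(\mathbf a,\xi):\xi\in\mathcal L(\mathbf a)\}$ is a covering of the space of distinct points [CS, Lemma 3.3]. We give it the pulled-back volume.

The vector field in (1.2) has bounded divergence on $\mathcal X$. Indeed, $\Delta_xG_0=|M|^{-1}$ off the diagonal, harmonic fields are curl-free, and the derivative of $\xi$ with respect to $\mathbf a$ is bounded.

The sublevel set $\mathcal X_K=\{W\le K\}$ is forward invariant. On it, $\|\xi\|_2^2\le C\log(2/\rho)$ and $|\nabla W|\le C/\rho$. The number of its points above a given $\mathbf a$ is at most a power of $\log(2/\rho)$, up to a constant.

Let $\Sigma\subset M^n$ be the set where three points coincide or two different pairs coincide. It is a finite union of submanifolds of codimension four. By Hölder's inequality with exponents $3/2$ and $3$, the function $|\nabla W|/\operatorname{dist}(\mathbf a,\Sigma)$ is integrable on $\mathcal X_K$. Let $T_1$ be the maximal existence time. The bound on the divergence gives, for each $S$,
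$$\int_{\mathcal X_K}\int_0^{\min\{S,T_1\}}\Big|\frac d{dt}\log\operatorname{dist}(\mathbf a(t),\Sigma)\Big|\,dt<\infty .$$
So almost every trajectory with $T_1<\infty$ stays away from $\Sigma$.

Along such a trajectory $\liminf\rho=0$. When $\rho$ is small, only one pair is close, and it has opposite signs because $W\le K$. The other forces are $O(\sqrt{\log(1/\rho)})$, so $(\rho^2)'\le-c$. It follows that $\rho^2\ge c(T_1-t)$ and that $|\mathbf a'|\le C/\rho$ is integrable. The collision is therefore simple. The limit flux lies in the lattice of the survivors, by the defining formula of that lattice in [CS, Section 3.2].

To iterate, write $a_1-a_2=re^{i\vartheta}$ in an isothermal chart. Locally, $W$ is $2\pi\log r$ plus a smooth function. Multiplied by $r$, the vector field in (1.2) is therefore smooth up to $\{r=0\}$ in the variables $(r,\vartheta,a_2,\dots,a_n)$. It is also transverse to $\{r=0\}$. Hence the map sending the initial state to the state of the survivors is locally a submersion, and it pulls null sets back to null sets. We conclude by induction on $n$. $\square$

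## 4. Vortices: the stationary case

In this section $u$ does not depend on time, and $0<\delta\le1$. We write $Z=\xi(u)+\nabla\varphi(u)$ and $\hat u=u/|u|$.

Suppose that $|u|\le1$ and $F_\varepsilon(u)\le CL$. Since $\operatorname{div}Z=(h,iu)$, we have $\|Z\|_{H^1}\lessapprox1+N$. The Sobolev inequality $\|Z\|_q\le C\sqrt q\,\|Z\|_{H^1}$ with $q=L$ then gives
$$\|Z\|_{L^2(B_R)}\lessapprox R(1+N)\qquad\text{for }R\ge\varepsilon.\tag{4.1}$$

**Proposition 4.1.** *There is $\eta=\eta(M,n,\delta)\in(0,1/100)$ with the following property. Let $u$ be smooth, with*
$$|u|\le1,\qquad\varepsilon|Du|+\varepsilon^2|D^2u|\le C,\qquad F_\varepsilon(u)\le\pi(n+2-\delta)L,\qquad N\le\varepsilon^{-\eta}.$$
*Suppose that $\|\omega(u)-\omega_{\mathbf b}\|_\flat\le\rho_*/10$, where $\varepsilon^\eta\le\rho_*\le\rho(\mathbf b)$. Then there are zeros $z_k$ of $u$ with $\operatorname{dist}(z_k,b_k)\le\rho_*/10$, and a radius $s\in[\varepsilon,\sqrt\varepsilon]$, such that:*

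1. *$\{|u|\le1/2\}\subset\bigcup_kB_{C\varepsilon}(z_k)$, and the $k$-th disc has index $d_k$;*
2. *$\int_{B_s(z_k)}e_\varepsilon(u)=\pi\log(s/\varepsilon)+\gamma+O(\varepsilon^{2\eta})$;*
3. *with $J=j_{\mathbf z}+Z$,*
$$\int_{M\setminus\bigcup B_s(z_k)}|Du-J\otimes i\hat u|^2+\varepsilon^{-2}V^2\le\varepsilon^{4\eta};$$
4. *$F_\varepsilon(u)=n(\pi L+\gamma)+W(\mathbf z,\xi(u))+\frac12\|\nabla\varphi(u)\|_2^2+O(\varepsilon^\eta)$.*

*Proof.* Let $S=\{|u|\le1-\delta_0\}$, where $\delta_0$ is a small constant fixed in Step 3.

*Step 1 (Clusters).* Let $x\in S$ and $\varepsilon\le r\le\sqrt\varepsilon$. The gradient bound gives $\varepsilon^{-2}\int_{B_r(x)}V^2\ge c$. We test (2.5) with the radial field $r\partial_r$ on $B_r(x)$ and obtain
$$c\le Cr\int_{\partial B_r(x)}e_\varepsilon+CrL(1+N).$$
The last term tends to zero. Integrating against $dr/r$, we find $\int_{B_{\sqrt\varepsilon}(x)}e_\varepsilon\ge cL$. So $S$ is covered by at most $I=I(M,n)$ balls of radius $3\sqrt\varepsilon$ centred in $S$.

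Set $\nu_0=\delta/(2n+4)$, $\nu_*=4^{-I^2}\nu_0$ and $\eta=\nu_*/100$. By the pigeonhole principle there is $\nu\in[\nu_*,\nu_0]$ such that no two centres are at a distance in $(\varepsilon^\nu,\varepsilon^{\nu/4}]$. Hence
$$S\subset\bigcup_iB_{s_0}(z_i),\qquad s_0=5\varepsilon^\nu,$$
where the $z_i\in S$ are at mutual distances at least $\frac12\varepsilon^{\nu/4}$. Let $\mathsf d_i$ be the index of the $i$-th disc. If $\mathsf d_i\ne0$, we choose $z_i$ to be a zero of $u$.

*Step 2 (Charges).* By (2.8), $|\mathsf d_i|\lessapprox1$. We use the lower bound of Jerrard [Je] and Sandier [Sa]: a planar map with modulus at least $1/2$ on $B_{2s_0}\setminus B_{s_0}$ and degree $\mathsf d\neq0$ has energy at least $\pi|\mathsf d|\big(\log\frac{s_0}{|\mathsf d|\varepsilon}-C\big)$ in $B_{2s_0}$. Passing to coordinates changes the energy by $o(1)$. Therefore
$$\sum_i|\mathsf d_i|\le\frac{n+2-\delta}{1-\nu_0}+o(1)<n+2 .$$
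Since $\sum\mathsf d_i=\chi(M)$ has the parity of $n$, we get $\sum|\mathsf d_i|\le n$.

By (2.8) we have $\|\omega(u)-2\pi\sum\mathsf d_i\delta_{z_i}\|_\flat\lessapprox s_0$. Testing with $(\rho_*/10-\operatorname{dist}(\cdot,b_k))_+$ shows that a cluster with the sign of $d_k$ lies within $\rho_*/10$ of each $b_k$. So exactly $n$ clusters are charged, and their indices are the $d_k$. Let $\mathbf z$ be the $n$-tuple of their centres, and let $J=j_{\mathbf z}+Z$.

*Step 3 (The outer estimate).* Let $M_r=M\setminus\bigcup_iB_r(z_i)$. We claim that
$$\int_{M_r}|Du-J\otimes i\hat u|^2+\varepsilon^{-2}V^2\lessapprox\frac{s_0}r\qquad\text{for }10s_0\le r\le\varepsilon^\eta.\tag{4.2}$$
The proof uses only that $S$ lies in the disjoint discs $B_{s_0}(z_i)$ and that $s_0\ge\varepsilon$.

On $M_{s_0}$, the field $\hat\jmath$ is locally the gradient of a phase minus a bounded connection form. It solves $\operatorname{div}(|u|^2\hat\jmath)=(h,iu)$. If $\delta_0$ is small, the interior $W^{1,4}$ estimate holds for this equation. Applying it on discs of radius comparable to $r$, we get
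$$\int_{M_{r/4}}|\hat\jmath|^4\le Cr^{-2}\big(\|\hat\jmath\|_2^2+1+r^2N^2\big)^2\lessapprox r^{-2}.$$
Since $\|V\|_4^2\le\|V\|_2\lessapprox\varepsilon$, it follows that $\int_{M_{r/4}}V^2|\hat\jmath|^2\lessapprox\varepsilon/r$.

The modulus solves $\Delta|u|-|u||\hat\jmath|^2+\varepsilon^{-2}V|u|=(h,\hat u)$. We multiply by $\chi^2(1-|u|)$, where $\chi$ is a cut-off between $M_{r/2}$ and $M_{r/4}$. This gives
$$\int_{M_{r/2}}\big|\nabla|u|\big|^2+\varepsilon^{-2}V^2\le C\varepsilon^2\Big(\int_{M_{r/4}}|\hat\jmath|^4+N^2\Big)+Cr^{-2}\|V\|_2^2\lessapprox\frac{\varepsilon^2}{r^2}.$$

Let $\Pi$ be the orthogonal projection onto curl-free fields, so that $Z=\Pi j$. The Hodge decomposition of $\hat\jmath$ gives
$$\hat\jmath-J=-i\sum_i\int_{B_{s_0}(z_i)}\big(\nabla_xG_0(\cdot,y)-\nabla_xG_0(\cdot,z_i)\big)\hat\omega(y)\,dy+\Pi(\hat\jmath-j).$$
By (2.1) and (2.8), the first term is $\lessapprox s_0/r$ in $L^2(M_r)$.

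For the second term we split $\hat\jmath-j$ in two parts. Its restriction to $M_{r/2}$ is $V\hat\jmath$, which is $\lessapprox(\varepsilon/r)^{1/2}$ in $L^2$. The rest is $\lessapprox\varepsilon$ in $L^1$. Since the kernel of $\Pi$ is $O(\operatorname{dist}^{-2})$, this part contributes $\lessapprox\varepsilon/r$ in $L^2(M_r)$.

Finally, $Du=\nabla|u|\otimes\hat u+|u|\,\hat\jmath\otimes i\hat u$, and (4.2) follows.

*Step 4 (The cores).* Fix a cluster, with index $\mathsf d\in\{0,\pm1\}$, and use coordinates centred at $z_i$. Then
$$\Delta v+\varepsilon^{-2}Vv=\tilde h,\qquad\tilde h=h_1+(1-\Omega)\varepsilon^{-2}Vv,\qquad|h_1|\le C(|h|+|\nabla v|+1).$$
We apply (4.2) with $r=\varepsilon^{\nu/2}$, together with (4.1). By Fubini's theorem there is $R\in[\varepsilon^{\nu/2},2\varepsilon^{\nu/2}]$ such that
$$R\int_{\partial B_R}\Big|\nabla v-i\mathsf d\frac v{|v|}\nabla\vartheta\Big|^2+\varepsilon^{-2}V^2\lessapprox\varepsilon^{\nu/2}.\tag{4.3}$$

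Let $\mathsf f(r)=f(r/\varepsilon)$ if $|\mathsf d|=1$, and $\mathsf f=1$ if $\mathsf d=0$. Following [Mi], we set $w=v/\mathsf f$ and $q=1-|w|^2$. The bounds on $Du$ and $D^2u$ show that $w$ is bounded and that $|w_r|\le C/\varepsilon$. Here we use that $v(0)=0$ when $\mathsf d\neq0$. We have
$$\Delta w+2\frac{\mathsf f'}{\mathsf f}w_r+\frac{\mathsf d^2}{r^2}w+\varepsilon^{-2}\mathsf f^2qw=\frac{\tilde h}{\mathsf f}.$$
Multiplying by $rw_r$ and integrating, we obtain
$$\int_{B_R}2\frac{r\mathsf f'}{\mathsf f}|w_r|^2+\frac{\mathsf f^2+r\mathsf f\mathsf f'}{2\varepsilon^2}\,q^2=\beta(R)-\beta(0+)+\int_{B_R}\Big(\tilde h,\frac{rw_r}{\mathsf f}\Big),$$
where
$$\beta(r)=\frac12\int_0^{2\pi}\Big(|w_\vartheta|^2-\mathsf d^2|w|^2-r^2|w_r|^2+\frac{r^2\mathsf f^2q^2}{2\varepsilon^2}\Big)d\vartheta .$$

If $|\mathsf d|=1$, then as $r\to0$ the function $w$ tends to a linear combination of $e^{i\vartheta}$ and $e^{-i\vartheta}$. So $\beta(0+)=0$, and this is clear for $\mathsf d=0$ as well. By (4.3), $|\beta(R)|\lessapprox\varepsilon^{\nu/4}$.

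Since $\|rw_r/\mathsf f\|_{L^2(B_R)}\lessapprox R$, the term $h_1$ contributes $\lessapprox R(1+N)$. For the remaining part of $\tilde h$ we use
$$V(w,w_r)=-\tfrac12(1-\mathsf f^2)q_r-\tfrac14\mathsf f^2(q^2)_r$$
and integrate by parts in $r$. We have $\|q\|_{L^2(B_R)}+\|1-\mathsf f^2+r\mathsf f'\|_{L^2(B_R)}\lessapprox\varepsilon$, and (4.3) controls the boundary terms. So this part contributes $\lessapprox R^2$.

Both terms on the left of the identity are nonnegative. We conclude that
$$\varepsilon^{-2}\int_{B_R}\big(|v|^2-\mathsf f^2\big)^2\lessapprox\varepsilon^{\nu/4}.\tag{4.4}$$
By the gradient bound, $|v|^2-\mathsf f^2\to0$ uniformly on $B_{R/2}$. This excludes $\mathsf d=0$, because $z_i\in S$. It also gives $S\subset\bigcup_kB_{C\varepsilon}(z_k)$, which proves (1).

*Step 5 (The energy).* We may now use (4.2) with $s_0=C\varepsilon$. Taking $r=s:=\varepsilon^{1-\nu_*/16}$ proves (3).

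By the equation for $v$, its Euclidean energy density is
$$e_\varepsilon(v)=\tfrac14\Delta|v|^2+\varepsilon^{-2}\big(\tfrac12|v|^2V+\tfrac14V^2\big)-\tfrac12(\tilde h,v).$$
The same formula, with $\tilde h=0$, holds for $U(\cdot/\varepsilon)$. Let $\chi$ be a cut-off between $B_s$ and $B_{2s}$. By (4.4),
$$\Big|\int\chi\,\big(e_\varepsilon(v)-e_\varepsilon(U(\cdot/\varepsilon))\big)\Big|\le C\varepsilon^{-2}\big\||v|^2-\mathsf f^2\big\|_{L^1(B_{2s})}+\|\tilde h\|_{L^1(B_{2s})}\lessapprox\varepsilon^{\nu_*/16}.$$
On $B_{2s}\setminus B_s$, both densities equal $1/(2r^2)$ up to an $L^1$ error $\lessapprox\varepsilon^{\nu_*/32}$, by (4.2) and (4.1). Now (2) follows from (2.4).

Finally, Green's formula gives
$$\frac12\int_{M_s}|j_{\mathbf z}|^2=\pi n\log\frac1s+W_0(\mathbf z)+O(sL/\rho_*).$$
Also $\int_M(j_{\mathbf z},Z)=0$, and $\int_{B_s(z_k)}(|j_{\mathbf z}|+|Z|)|Z|\lessapprox\sqrt s\,(1+N)^2$. With (2) and (3), this proves (4). $\square$

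## 5. Vortices: the dynamical case

We work on a subinterval of $[0,TL]$, which we translate to $[0,t_1]$. On it we assume that $F_\varepsilon(u)\le\pi(n+2-\delta)L$, and we let $\eta$ be given by Proposition 4.1.

We call a time *good* if $t\ge\varepsilon^2$ and $N(t)\le\varepsilon^{-\eta}$, and *bad* otherwise. The bad times have measure $\lessapprox\varepsilon^{2\eta}$. Hence, for any function $w$ with $\|w\|_2\lessapprox1$,
$$\int_{\text{bad}}(1+N+|w|)\,dt\lessapprox\varepsilon^\eta.\tag{5.1}$$

We also record that $\operatorname{Err}$ varies slowly. By (2.6)–(2.8) and (3.2), the time derivatives of $\omega(u)$ and $\omega_{\bar{\mathbf a}}$ in the flat norm are $\lessapprox1$ in $L^2(dt)$. The same holds for the two fluxes, and for the two phases in $L^1(M)$. A deletion changes $\omega_{\bar{\mathbf a}}$ by $O(\sqrt\varepsilon)$. Using Nash's inequality for the phases, we get
$$|\operatorname{Err}(t)-\operatorname{Err}(t')|\lessapprox|t-t'|^{1/4}+\sqrt\varepsilon\qquad\text{for }|t-t'|\le1.\tag{5.2}$$
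The same bound holds for each of the three terms of $\operatorname{Err}$.

### 5.1. The true vortices almost solve the law with memory

Let $\rho_*=\varepsilon^\beta$ with $0<\beta<\eta$. Assume that Proposition 4.1 applies, with this $\rho_*$, at every good time. Let $z_k(t)$ be the zeros that it provides. In this subsection, residuals are computed with initial flux $\xi(u(0))$ and initial phase $\varphi(u(0))$.

**Proposition 5.1.** *Let $\varepsilon^\eta\le\varsigma\le\rho_*/20$. Let $\mathbf a$ be a curve with $\|\dot{\mathbf a}\|_2\lessapprox1$ and $\rho(\mathbf a)\ge\rho_*/2$, such that $\operatorname{dist}(a_k,z_k)\le\varsigma$ at good times.*

1. *For every time-dependent vector field $X$ and every $t\le t_1$,*
$$\Big|\int_0^t\Big(\int_M(X,Q)-2\pi\sum_kd_k\big(X(a_k),\dot a_k\big)\Big)\Big|\lessapprox\varsigma\,\|X\|_{C^1([0,t]\times M)}.$$
2. *If $\varsigma\le\ell\le\rho_*^2$, there are functions $\mathcal F_k$ with $|\mathcal F_k|\le C\sqrt L\,N$ and*
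$$\|\lambda_{\ell^2}\dot a_k-\mathcal F_k\|_*\lessapprox\ell\rho_*^{-1}+\varsigma\ell^{-1}.$$
3. *For the same $\ell$, we have $\|\mathcal R^{\ell^2}[\mathbf a]\|_*\lessapprox\ell\rho_*^{-2}+\varsigma\ell^{-4}$.*

*Proof. Step 1 (The vorticity flux).* Normalize $\|X\|_{C^1}=1$. We have $Q-\hat Q=i\partial_t(j-\hat\jmath)-i\nabla(\sigma-\hat\sigma)$. By (2.8), we may therefore replace $Q$ by $\hat Q$ at a cost $\lessapprox\varepsilon$. By (5.1), we may assume that both endpoints of the time integral are good.

Let $\chi_k=\chi(\operatorname{dist}(\cdot,a_k)/\rho_*)$, where $\chi=1$ on $[0,1/5]$ and $\chi=0$ on $[1/3,\infty)$. We test $\partial_t\hat\omega+\operatorname{div}\hat Q=0$ with
$$\phi(t,x)=\sum_k\chi_k(x)\,\big(X(t,a_k),x-a_k\big).$$
At all times, $|\nabla\phi|\le C$ and $|\partial_t\phi|\le C(1+|\dot{\mathbf a}|)$. So the bad times contribute $\lessapprox\varepsilon^\eta$.

At good times, $\hat\omega$ and $\hat Q$ are supported within $2\varsigma$ of the $a_k$. Near $a_k$ we have
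$$\phi=O(\varsigma),\qquad\nabla\phi=X+O(\varsigma),\qquad\partial_t\phi=-\big(X(a_k),\dot a_k\big)+O\big(\varsigma(1+|\dot{\mathbf a}|)\big).$$
Together with (2.8), this proves (1).

*Step 2 (The friction).* For $y\in M$, define the vector-valued function
$$\zeta_y(x)=e^{-|x-y|^2/4\ell^2}P_y(x-y),$$
using the ambient norm. It satisfies $|\zeta_y|\le C\ell$ and $|\nabla^q\zeta|\le C\ell^{1-q}$. By (2.6), applied to each component,
$$\frac d{dt}\int\zeta_{a_k}e_\varepsilon=\Big(\int\partial_y\zeta_{a_k}\,e_\varepsilon\Big)\dot a_k-\int\zeta_{a_k}|\partial_tu|^2+\mathcal F_k,\qquad\mathcal F_k:=-\int\big(\partial_tu,D_{\nabla\zeta_{a_k}}u\big).$$
Clearly $|\mathcal F_k|\le C\sqrt L\,N$. The left-hand side and the term containing $|\partial_tu|^2$ are $\lessapprox\ell$ in $\|\cdot\|_*$. By (5.1), it remains to evaluate $\int\partial_y\zeta_{a_k}e_\varepsilon$ at good times.

We replace $a_k$ by $z_k$, at a cost $\lessapprox\varsigma/\ell$, and use coordinates centred at $z_k$. Outside $B_R$, with $R=\ell L$, the Gaussian is smaller than any power of $\varepsilon$. In $B_R$, let $\zeta^0(x)=e^{-r^2/4\ell^2}x$. Taylor expansion of the embedding gives
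$$\partial_y\zeta=-\nabla\zeta^0+O(r),\qquad\nabla^2\zeta=\nabla^2\zeta^0+O(r).\tag{5.3}$$
Write $J=d_k\nabla\vartheta+J_1$, where $J_1=j_{\mathbf z}^k+Z$. By (4.1),
$$\|J_1\|_{L^2(B_R)}\lessapprox\min\{1,\ \ell(\rho_*^{-1}+N)\}.\tag{5.4}$$

The angular average of $\nabla\zeta^0$ is $e^{-r^2/4\ell^2}(1-r^2/4\ell^2)\,\mathrm{Id}$. We use statements (2) and (3) of Proposition 4.1, together with (5.4). They show that $\int\nabla\zeta^0e_\varepsilon$ equals the identity matrix times
$$\pi\log\frac s\varepsilon+\gamma+\pi\int_s^\infty e^{-r^2/4\ell^2}\Big(1-\frac{r^2}{4\ell^2}\Big)\frac{dr}r=\lambda_{\ell^2}+O(s^2/\ell^2),$$
up to an error $\lessapprox\varepsilon^\eta+\ell(\rho_*^{-1}+N)$. Multiplying the errors by $|\dot a_k|$ and integrating in time proves (2).

*Step 3 (The force).* We evaluate $\mathcal F_k$ at a good time. By (2.5), $\mathcal F_k=\int\mathsf T:\nabla^2\zeta_{a_k}$ up to an error $\lessapprox\ell$. We replace $a_k$ by $z_k$, use (5.3), and apply statement (3) of Proposition 4.1. We obtain
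$$\mathcal F_k=\int_{B_R\setminus B_s}\Big(J\otimes J-\frac12|J|^2\,\mathrm{Id}\Big):\nabla^2\zeta^0\,dx,$$
up to an error $\lessapprox\ell+\varsigma\ell^{-2}$.

The part quadratic in $\nabla\vartheta$ vanishes, because its integrand is odd. By (5.4), the part quadratic in $J_1$ is $\lessapprox\ell(\rho_*^{-2}+N^2)$.

For the mixed part, fix a unit vector $e$ and let $\zeta^e=(\zeta^0,e)$. The $e$-component of the mixed part is $d_k\int(J_1,Y)$, where
$$Y=\big(2\nabla^2\zeta^e-\Delta\zeta^e\,\mathrm{Id}\big)\nabla\vartheta .$$
The field $Y$ is bounded by $C\ell^{-2}$, so we may extend the integral to $B_s$. Both $\vartheta$ and $(ie,x)/r^2$ are harmonic away from the origin. Hence, with $p^0=(4\pi\ell^2)^{-1}e^{-r^2/4\ell^2}$,
$$\operatorname{div}Y=\Delta\big(\nabla\zeta^e,\nabla\vartheta\big)=\Delta\Big[\big(1-e^{-r^2/4\ell^2}\big)\frac{(ie,x)}{r^2}\Big]=2\pi\,(ie,\nabla p^0).$$
Since $Y$ is bounded, this identity holds in distributions across the origin.

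The field $J_1$ differs from the curl-free field $j_{\mathbf z}^k(z_k)+Z$ by $O(r\rho_*^{-2})$. Integrating by parts twice, we find that the mixed part equals
$$-2\pi d_k\,i\Big(j^k_{\mathbf z}(z_k)+\int_{B_R}p^0Z\,dx\Big),$$
up to an error $\lessapprox\ell\rho_*^{-2}+\varsigma\ell^{-2}$.

By the expansion of the heat kernel on $1$-forms and (4.1), the last integral is $(\xi+\nabla e^{\ell^2\Delta}\varphi)(z_k)$ up to an error $\lessapprox\ell(1+N)$. We now use (3.1), move back from $z_k$ to $a_k$, and treat the bad times with (5.1). This gives
$$\int_0^{t_1}\Big|\mathcal F_k+\nabla_{a_k}W(\mathbf a,\xi(u))+2\pi d_k\,i\nabla e^{\ell^2\Delta}\varphi(u)(a_k)\Big|\,dt\lessapprox\ell\rho_*^{-2}+\varsigma\ell^{-2}.\tag{5.5}$$

*Step 4 (The memory).* We solve (2.7) by Duhamel's formula and apply (1). For the flux, the test fields $X$ are harmonic. For $\nabla e^{\ell^2\Delta}\varphi(u(t))(x)$, they are the components of $\nabla_x\,i\nabla_yG_{t-s+\ell^2}(x,\cdot)$, and their $C^1$ norm is at most $C\ell^{-4}$.

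Thus, up to a uniform error $\lessapprox\varsigma\ell^{-4}$, we have $\xi(u)=\xi[\mathbf a]$ and
$$2\pi d_k\,i\nabla e^{\ell^2\Delta}\varphi(u(t))(a_k)=\mathcal M_k^{\ell^2}[\mathbf a]+2\pi d_k\,i\nabla e^{(t+\ell^2)\Delta}\varphi(u(0))(a_k).$$
Together with (2) and (5.5), this proves (3). $\square$

### 5.2. Tracking the vortices up to a small separation

**Proposition 5.2.** *Given $n$, $\delta$ and $\alpha_0,\Lambda>0$, there is $\alpha>0$ such that the following holds for every sufficiently small $\beta>0$. Suppose that no deletion occurs in $(0,t_1]$ and that*
$$F_\varepsilon(u(0))\le\pi(n+2-\delta)L,\qquad\operatorname{Err}(0)\le\varepsilon^{\alpha_0},\qquad\bar\rho\ge\varepsilon^\beta,\qquad\int_0^{t_1}\bar\rho^{-2}\le\Lambda\beta L^2.$$
*Then $\operatorname{Err}\le\varepsilon^\alpha$ on $[0,t_1]$. At good times Proposition 4.1 applies, and $|\mathbf z-\bar{\mathbf a}|\le\varepsilon^\alpha$. At good times with $N+\|\Delta\bar\varphi\|_2\le\varepsilon^{-\alpha/2}$, we also have*
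$$\big|F_\varepsilon(u)-n(\pi L+\gamma)-\mathcal E\big|\le\varepsilon^{\alpha/3}.\tag{5.6}$$

*Proof.* Set
$$\mu=\min\{\mu_0,\alpha_0,\eta/15\},\qquad\ell=\varepsilon^\mu,\qquad\alpha=\mu/9,\qquad\rho_*=\varepsilon^\beta,$$
with $\beta\le\alpha/4$. By continuity, it suffices to prove the estimates under the additional assumption that $\|\omega(u)-\omega_{\bar{\mathbf a}}\|_\flat\le\rho_*^2$ on $[0,t_1]$, since they improve this bound. Under this assumption, Proposition 4.1 applies at good times.

*Step 1 (A curve that follows the vortices).* Let $\chi_k$ be the cut-off used above, now centred at $\bar a_k$. Define
$$a^0_k(t)=P\Big(\bar a_k+\frac{d_k}{2\pi}\int_M\chi_k(x)\,(x-\bar a_k)\,\omega(u)\Big).$$
Then $|\mathbf a^0(t)-\bar{\mathbf a}(t)|\le C\|\omega(u)-\omega_{\bar{\mathbf a}}\|_\flat$ at all times, and $|\mathbf a^0(t)-\mathbf z(t)|\lessapprox\varepsilon$ at good times. By (2.6) and (2.8), the speed of this curve is $\lessapprox N+|\dot{\bar{\mathbf a}}|$.

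This bound on the speed is too weak for Lemma 3.3, so we modify the curve. We apply Proposition 5.1(2) to it, with $\varsigma=\varepsilon^\eta$ and scale $\varepsilon^{\eta/2}$, and we set
$$a_k(t)=P\Big(a^0_k(0)+\lambda_{\varepsilon^\eta}^{-1}\int_0^t\mathcal F_k\Big).$$
The new curve is within $\frac12\varepsilon^{\eta/3}$ of the old one. Moreover, $\|\dot{\mathbf a}\|_2^2\le CL^{-1}\int N^2\le C$.

*Step 2 (Comparison at resolution $\ell^2$).* By Proposition 5.1(3) with $\varsigma=\varepsilon^{\eta/3}$,
$$\|\mathcal R^{\ell^2}[\mathbf a]\|_*\lessapprox\ell\rho_*^{-2}.$$

The curve $\bar{\mathbf a}$ solves (1.3) at resolution $\varepsilon$, with initial flux $\bar\xi(0)$ and with $e^{(t+\varepsilon/2)\Delta}\bar\varphi(0)$ in place of $e^{(t+\varepsilon)\Delta}\varphi^0$. The function
$$\phi=e^{\ell^2\Delta}\varphi(u(0))-e^{\varepsilon\Delta/2}\bar\varphi(0)$$
satisfies $\|\phi\|_2\lessapprox\ell$ and $\|\nabla\phi\|_2\lessapprox1$. By (2.3), $\int_0^\infty\|\nabla e^{t\Delta}\phi\|_\infty\,dt\lessapprox\ell$. The initial fluxes differ by at most $\ell$. With (3.4), we obtain $\|\mathcal R^{\ell^2}[\bar{\mathbf a}]\|_*\lessapprox\ell$.

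Lemma 3.3 now yields
$$\sup|\mathbf a-\bar{\mathbf a}|\lessapprox\ell\,\varepsilon^{-2\beta}\exp\big(C\sqrt L+C\Lambda\beta L\big),$$
where the constants in the exponential do not depend on $\beta$. If $\beta$ is small, this is at most $\ell^{1/2}$.

*Step 3 (Conclusion).* At good times, $\operatorname{dist}(z_k,\bar a_k)\le2\ell^{1/2}$. By (2.8) and (5.2), it follows that $\|\omega(u)-\omega_{\bar{\mathbf a}}\|_\flat\lessapprox\ell^{1/2}$ at all times.

We apply Proposition 5.1(1) to the curve $\bar{\mathbf a}$ and compare (2.7) with (3.2). The fluxes differ by $\lessapprox\ell^{1/2}$. For $\theta=\ell^{1/4}$, we get
$$\big\|e^{\theta\Delta}\varphi(u)-e^{(\theta-\varepsilon/2)\Delta}\bar\varphi\big\|_2\lessapprox\ell^{1/2}\theta^{-3/2}=\ell^{1/8}.$$
Removing the heat semigroups costs $\lessapprox\sqrt\theta=\ell^{1/8}$. Hence $\operatorname{Err}\le\ell^{1/9}=\varepsilon^\alpha$.

Finally, (5.6) follows from statement (4) of Proposition 4.1 and from
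$$\big|\,\|\nabla\varphi(u)\|_2^2-\|\nabla\bar\varphi\|_2^2\,\big|\le\|\varphi(u)-\bar\varphi\|_2\,\big(N+\|\Delta\bar\varphi\|_2\big).\qquad\square$$

### 5.3. Vortex dynamics: Proof of Theorem 1

We may assume that $\delta\le1$, and we return to the original time variable.

*The initial time.* There is a good time $t\lessapprox\varepsilon^{2\eta}$. By (2.6) and (2.8), $\|\omega(u(t))-\omega(u^0_\varepsilon)\|_\flat\lessapprox\varepsilon^\eta$. So Proposition 4.1 applies at time $t$ with $\mathbf b=\mathbf a^0$, and it gives $\|\omega(u^0_\varepsilon)-\omega_{\mathbf z}\|_\flat\lessapprox\varepsilon^\eta$.

By the choice of $\bar{\mathbf a}(0)$, we obtain $\operatorname{Err}(0)\lessapprox\varepsilon^\eta$ and $\bar{\mathbf a}(0)\to\mathbf a^0$. Hence Proposition 3.4 applies, and statement (3) of the theorem follows.

*The induction.* Let $n_q=n-2q$. We show that for $q=0,\dots,p$ there are $\alpha_q,\delta_q>0$ such that
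$$\operatorname{Err}\le\varepsilon^{\alpha_q}\ \text{ on }[0,\bar t_q],\qquad F_\varepsilon(u(\bar t_q))\le\pi(n_q+2-\delta_q)L.\tag{5.7}$$
We have just proved this for $q=0$. Assume it for $q-1$.

By (3.5), Proposition 5.2 applies on $[\bar t_{q-1},t(\varepsilon^\beta)]$ for a small $\beta\le\alpha/4$. It gives $\operatorname{Err}\le\varepsilon^\alpha$ on this interval.

The remaining interval $[t(\varepsilon^\beta),\bar t_q]$ has length at most $CL\varepsilon^{c\beta}$, again by (3.5). So (5.2) extends the bound on $\operatorname{Err}$ up to $\bar t_q$, with a smaller exponent.

It remains to bound the energy. Since $\|\dot{\bar{\mathbf a}}\|_2\le C$, the interval $[t(2\varepsilon^\beta),t(\varepsilon^\beta)]$ has length at least $c\varepsilon^{2\beta}$. It therefore contains a time at which $N+\|\Delta\bar\varphi\|_2\lessapprox\varepsilon^{-\beta}$. At that time, (5.6) and (3.5) give
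$$F_\varepsilon(u)\le n_{q-1}(\pi L+\gamma)+\mathcal E+1\le\pi(n_q+2)L-c\beta L+C.$$
The energy is nonincreasing, so (5.7) holds for $q$. We do not need to know whether the true pair has already vanished at time $\bar t_q$. Proposition 4.1 shows that it is absent at every later good time.

*Conclusion.* On $[\bar t_p,TL]$ we have $\bar\rho\ge c$, so Proposition 5.2 applies to the whole interval. This proves statement (1).

Statement (2) follows from Propositions 4.1 and 5.2. The excluded times are the bad times, the intervals $[t(\varepsilon^\beta),\bar t_q]$, and the times at which $N+\|\Delta\bar\varphi\|_2>\varepsilon^{-\alpha/2}$, with the exponents of each stage. Their total measure is at most a positive power of $\varepsilon$. Taking the smallest of these finitely many exponents completes the proof. $\square$
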